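\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\cN}{\mathcal N}
\newcommand{\heat}[1]{e^{#1\partial_y^2}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Blow-up without separation for the Prandtl equations]{Blow-up without separation for the Prandtl equations with analytic data and a smooth shear force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a solution of the two-dimensional Prandtl system which starts from analytic data and breaks down in finite time without boundary layer separation. It is driven by an arbitrarily small force that is $C^\infty$ through the singular time and independent of the tangential variable. The singularity forms at an interior point at finite distance from the wall. Nevertheless $\nabla u\in L^p_tL^\infty$ for every $p<5/4$, and the normal velocity lies in $L^2_tL^\infty$. Thus, for the smoothly forced system, breakdown does not imply separation, and the Beale--Kato--Majda continuation principle fails in the analytic class and in every Gevrey class.
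\end{abstract}

\maketitle

\section{Introduction and main results}

The flow in a thin layer along a wall at high Reynolds number is modelled by the Prandtl equations. With zero outer flow and a tangential force $f$, they read
\begin{equation}\label{prandtl}
\left\{
\begin{aligned}
&\p_tu+u\p_xu+v\p_yu-\p_y^2u=f,\qquad t>0,\quad x\in\mathbb T,\quad y>0,\\
&\p_xu+\p_yv=0,\\
&u|_{y=0}=v|_{y=0}=0,\qquad \lim_{y\to+\infty}u=0,\qquad u|_{t=0}=u_0.
\end{aligned}
\right.
\end{equation}
Here $u$ and $v$ are the tangential and normal velocities. See \cite{OS} for background.

The local theory is well developed. Data that are monotone in $y$ can be treated in Sobolev spaces \cite{OS,AWXY,MW}. For such data there are also a blow-up criterion \cite{WZ} and, under a favorable pressure, global results \cite{XZ,JLY}. Without monotonicity the linearized equation is ill-posed in Sobolev spaces \cite{GD}, and the first existence theorems required analyticity \cite{SC,KV}. For data with non-degenerate critical points, G\'erard-Varet and Masmoudi \cite{GM} reached the Gevrey class $G^{7/4}$ in $x$, and Li and Yang \cite{LY} reached $G^2$. The structural assumption was then removed by Dietert and G\'erard-Varet \cite{DG}, and in three dimensions by Li, Masmoudi and Yang \cite{LMY}.

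These theorems do not say how a solution can cease to exist. The classical answer, due to Sears and Telionis \cite{ST} and to van Dommelen and Shen \cite{VS}, is that a singularity means \emph{separation}: the fluid is compressed infinitely in $x$, and particles are ejected to $y=+\infty$. Breakdown was proved by E and Engquist \cite{EE} and by Kukavica, Vicol and Wang \cite{KVW}, using a closed equation on a symmetry axis. Collot, Ghoul, Ibrahim and Masmoudi \cite{CGIM} found a stable blow-up for that equation. In it $\p_xu$ grows like $(T-t)^{-1}$, the singular point escapes to $y=+\infty$, and the solution stays regular at finite heights. For the inviscid system, Collot, Ghoul and Masmoudi \cite{CGM} proved that every singularity away from the wall is a separation. Two questions follow.
\begin{enumerate}[(Q1)]
\item Can an analytic solution of the viscous system become singular at finite height, with no particle ejected?
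\item Can an analytic or Gevrey solution be continued as long as $\int\norm{\nabla u}_{L^\infty}dt$ is finite, as is the case for the Euler equations \cite{BB,BKM}?
\end{enumerate}
We answer both when a smooth \emph{shear force} $f=f(t,y)$ is allowed. Such a force is constant in $x$, so it brings no tangential roughness into the problem.

\begin{theorem}\label{main}
There exist $T>0$, an entire function $u_0(x,y)$ that is $2\pi$-periodic in $x$, and a force $f=f(t,y)\in C^\infty([0,\infty)^2)$ with
\begin{equation}\label{force}
f=0\ \text{ for }t\geq T,\qquad \sup_{t,y}e^y|\p_t^k\p_y^mf|<\infty\quad\text{for all }k,m\geq0,
\end{equation}
such that \eqref{prandtl} has a solution on $[0,T)$, smooth for $t>0$, with the following properties.
\begin{enumerate}[(i)]
\item For each $T'<T$ there is a strip $|\Im x|<\rho$ on which $u(t,\cdot,y)$ is holomorphic and $|u|\leq Ce^{-y}$ for all $t\leq T'$.
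\item The function $u$ is bounded and continuous up to $t=T$, the vorticity $\p_yu$ is bounded, and
\[
\int_0^T\Big(\norm{\p_xu(t)}_{L^\infty}^p+\norm{v(t)}_{L^\infty}^2\Big)\,dt<\infty\qquad\text{for all }1\leq p<5/4.
\]
\item There is a point $(x_*,y_*)$ with $0<y_*<\infty$ such that, for every neighborhood $\mathcal O$ of it and every $\gamma<1/2$,
\[
\limsup_{t\to T}\,(T-t)^\gamma\norm{\p_xu(t)}_{L^\infty(\mathcal O)}
=\limsup_{t\to T}\,(T-t)^\gamma\norm{v(t)}_{L^\infty(\mathcal O)}=+\infty.
\]
\end{enumerate}
Any finite number of the seminorms in \eqref{force} can be made arbitrarily small.
\end{theorem}

\begin{remark}
(a) By (ii), every particle travels a bounded distance before time $T$. Hence there is no separation in the sense of \cite{CGM}. By (i), the solution belongs to every Gevrey class in $x$ for $t<T$, and by (iii) it has no $C^1$ continuation. So for \eqref{prandtl} the answer to (Q1) is yes and the answer to (Q2) is no. To our knowledge, this is the first singularity of the viscous system, from analytic data, that is shown not to be a separation.

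(b) We do not settle (Q1) or (Q2) for $f=0$, and the force is essential to the mechanism. The theorem shows that a continuation principle as in (Q2) for $f=0$, if true, cannot be proved by an argument that tolerates a smooth shear force.
\end{remark}

\noindent{\bf The methodologies.} The solution is built in infinitely many stages. Each stage takes place in a new horizontal layer, just above the previous one. This layer is lifted almost rigidly by the fluid below, with a normal velocity proportional to a profile $V(x)$.

(i) The force acts at fixed heights, while the fluid moves through them. A stripe $e^{iy}$ written by the force therefore acquires an $x$-dependent phase. We superpose $N+1$ stripes with binomial coefficients and obtain a stripe of amplitude nearly $V^N$. Its momentum flux, computed against a stronger reference stripe, creates a new normal velocity proportional to $-\p_x^2(V^N)$. The layer contains very many wavelengths, so very weak stripes suffice.

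(ii) If $|V|$ has a single non-degenerate global maximum, then $-\p_x^2(V^N)$ is close to a multiple of
\[
H(x)=(1-x^2)e^{-x^2/2},
\]
compressed by a factor of order $\sqrt N$. Since $H$ has the same property, the step can be repeated. The normal scale decreases by a fixed factor at each stage, whereas $N\to\infty$. The amplitude of the force is proportional to the tangential scale, so the force is flat at time $T$.

(iii) The amplification in (i) makes the usual Cauchy--Kovalevskaya estimate for $v\p_yu$ too crude. We use a normal coordinate that is transported and diffused by the flow. In this coordinate $v$ disappears, and the system is local apart from the force. We then recover $v$ from the momentum integral.

Blow-up through successive layers with a smooth force is the strategy of C\'ordoba and Mart\'inez-Zoroa \cite{CM}; see also \cite{ABC}. There the force seeds each new oscillation, whereas here it contains no tangential oscillation at all. Driving a mean flow by the momentum flux of oscillations is familiar from convex integration and from the recent forced Navier--Stokes constructions; see \cite{LR}. The coordinate in (iii) combines Prandtl's transposition invariance with the idea behind the auxiliary functions of \cite{DG,LMY}. The complex domains in $y$ are of the type used in \cite{SC}.

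Section \ref{sec2} states the induction step, which is proved in Sections \ref{sec3}--\ref{sec5}. Theorem \ref{main} is deduced in Section \ref{sec6}. Two linear lemmas are proved in the Appendix.

\section{Rescaled Prandtl equation and the induction step}\label{sec2}

For $\delta,\rho>0$, the equations in \eqref{prandtl} are invariant under
\begin{equation}\label{scaling}
(u,v,f)\longmapsto\Big(\frac{\delta^2}{\rho}u,\ \delta v,\ \frac{\delta^4}{\rho}f\Big)(t_0+\delta^2t,\ x_0+\rho x,\ \delta y).
\end{equation}
In Sections \ref{sec2}--\ref{sec5} we use the rescaled variables, so the period in $x$ is an arbitrary number $P\geq100$. To the small parameter $\delta$ we attach
\[
\Lambda=\log(1/\delta),\qquad N=\lfloor\Lambda^{1/8}\rfloor,\qquad a=\exp(-\Lambda^{1/4}),\qquad \iota=\Lambda^{-2}.
\]
Three small absolute constants will appear: $r_0$ and $\eps_0$ are fixed in Section \ref{sec4}, and $\theta$ in Section \ref{sec5}. We always take $\delta$ small in terms of them. Constants $C$ depend only on $r_0$ and $\eps_0$. We write
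\[
A\lesssim B\quad\text{or}\quad A=O(B)\qquad\text{if}\qquad |A|\leq e^{C\sqrt\Lambda}B.
\]
The symbol $o(1)$ denotes a quantity tending to $0$ with $\delta$, uniformly in all other data. For all $c,C>0$,
\begin{equation}\label{hier}
\Lambda^CC^Na^c=o(1),\qquad \Lambda^CC^Na^{-N}\leq e^{\sqrt\Lambda},\qquad e^{C\sqrt\Lambda}\delta^c=o(a^C).
\end{equation}

We use complex domains in both variables. Put
\[
\ell(z)=1+\operatorname{dist}(\Re z,P\mathbb Z),\qquad \kappa(y)=\tanh(\delta^{1/4}\Re y),\qquad \gamma_\varsigma(\xi)=\xi+i\varsigma\kappa(\xi).
\]
For $0<r\leq r_0$ and $1/4\leq h\leq1$, set
\[
\Omega_r=\{z\in\mathbb C/P\mathbb Z:\ |\Im z|<r\ell(z)\},\qquad
D_h=\{\gamma_\varsigma(\xi):\ \xi>0,\ |\varsigma|<h\}.
\]
All functions on these sets are holomorphic. We call a function real if it is real for real arguments.

\begin{definition}
For $\xi_0\geq0$ let $w(\xi)=\exp(\delta\xi-|\xi-\xi_0|/\Lambda)$, and write $\norm{g}_w=\norm{w\,(g\circ\gamma_\varsigma)}_{L^2(\mathbb R_+)}$. With suprema over $|\varsigma|<h$ and $\xi_0\geq0$, define
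\[
|g|_h=\sup_{\varsigma,\xi_0}\big(\norm{g}_w+\norm{\p_yg}_w\big),\qquad
\norm{u}_{r,h}=\sup_{z\in\Omega_r}\ell(z)^{-1}|u(z,\cdot)|_h.
\]
For functions of $(t,y)$, define
\[
\langle F\rangle_t=\sup_{\varsigma,\xi_0}\Big(\int_0^t\norm{F(s)}_w^2\,ds\Big)^{1/2},\qquad
\cN_t(g)=\sup_{s\leq t}|g(s)|_h+\langle\p_y^2g\rangle_t.
\]
\end{definition}

If $z\in\Omega_r$ and $r<\tilde r\leq r_0$, the disc of radius $(\tilde r-r)\ell(z)/2$ about $z$ lies in $\Omega_{\tilde r}$, and $\ell$ is comparable to $\ell(z)$ on it. Hence, for $0\leq k\leq2$ and $F$ with values in any Banach space,
\begin{equation}\label{cauchy}
\sup_{\Omega_r}\ell^{1-k}|\p_zF|\leq\frac{C}{\tilde r-r}\sup_{\Omega_{\tilde r}}\ell^{-k}|F|.
\end{equation}
We denote by $\heat{t}$ the Dirichlet heat semigroup on the half-line.

\begin{definition}\label{adm}
Let $r\in[r_0/2,r_0]$ and $Y\in[1,2]$. Let $u^0$ be a real function on $\Omega_r\times D_1$ vanishing at $y=0$, and put
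\[
v^0=-\int_0^y\p_zu^0,\qquad V(z)=a^{-1}v^0(z,Y/\delta).
\]
We say that $u^0$ is $(\delta,r,Y)$-admissible if, on $\Omega_r\times D_1$,
\begin{enumerate}[(A1)]
\item $\norm{u^0}_{r,1}\leq\delta^{7/10}$;
\item $|v^0|\leq3a$;
\item $|v^0-aV|\leq\delta^{1/6}$ for $\Re y\geq Y/\delta$;
\item $|V-H|\leq\eps_0$ for $|\Re z|\leq P/2$.
\end{enumerate}
\end{definition}

Objects belonging to the next stage carry a hat. In particular,
\[
\hat\delta=\theta\delta,\qquad \hat r=r-\Lambda^{-3/2},\qquad \hat Y=Y+2\Lambda^{-2}.
\]
Note that $\hat a/a=1+o(1)$.

\begin{theorem}[Induction step]\label{step}
Let $\delta$ be sufficiently small, and let $u^0$ be $(\delta,r,Y)$-admissible with $\hat r\geq r_0/2$ and $\hat Y\leq2$. Put $T_1=N+\Lambda$. There is a real force $f(t,y)$, compactly supported in time in $(0,T_1)$, with
\begin{equation}\label{fbound}
|\p_t^k\p_y^mf|\leq C_{k,m}\,\delta^{-4(1+k+m)}e^{-\delta y}\qquad(y\geq0),
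\end{equation}
for which \eqref{prandtl} has a real solution on $[0,T_1]$ with datum $u^0$. On $\Omega_{\hat r}\times D_{1/2}$ it satisfies
\begin{equation}\label{ubound}
\norm{u(t)}_{\hat r,1/2}\lesssim\delta^{2/5},\qquad |v|\leq a^{3/4}.
\end{equation}
Moreover, there are $\bar x\in[-\frac12,\frac12]$ and $M\geq\sqrt N$ such that
\[
\hat u(z,y)=\theta^2M\,u(T_1,\bar x+z/M,\theta y)
\]
is $(\hat\delta,\hat r,\hat Y)$-admissible with period $MP$, and its normal velocity obeys $|\hat v(0,Y/\hat\delta)|\leq\hat a/4$.
\end{theorem}

\section{Proof of Theorem \ref{step}: evolution after a single pulse}\label{sec3}

Let $\tau=\delta^4$, and fix $0\leq\zeta\in C_c^\infty(\frac12,1)$ with $\int\zeta=1$. The \emph{pulse} associated with a function $g(y)$ is the force
\[
f_g(t,y)=\tau^{-1}\zeta(t/\tau)\,(\heat{t}g)(y).
\]
For the heat equation and $t\geq\tau$, it has the same effect as adding $g$ to the datum. For the Prandtl equation we have the following description.

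\begin{proposition}\label{pulse}
Let $r\in[r_0/2,r_0]$, $h\in[\frac12,1]$ and $1\leq t_1\leq\Lambda$. Let $u^0(z,y)$ and $g(y)$ be real and vanish at $y=0$, with
\[
\norm{u^0}_{r,h}+|g|_h\leq E:=e^{\sqrt\Lambda}\delta^{2/5}.
\]
Put
\begin{equation}\label{vtilde}
U(t)=\heat{t}(u^0+g),\qquad \tilde v(t,z,y)=-\int_0^y\p_zu^0+\p_z^2\int_0^t\!\!\int_0^yU^2.
\end{equation}
Suppose that $|\tilde v|\leq a^{4/5}$ on $[0,t_1]\times\Omega_{r-\iota/2}\times D_h$. Then \eqref{prandtl}, with datum $u^0$ and force $f_g$, has a real solution on $[0,t_1]$. There is a function $\varphi(z,y)$ such that, on $\Omega_{r-\iota}\times D_{h-\iota}$ and in the corresponding norm,
\begin{gather}
\norm{u(t)}\lesssim\delta^{2/5},\qquad v=\tilde v+O(\delta^{1/5}),\label{p1}\\
\norm{u(t_1)-U(t_1,z,y-\varphi)}\lesssim\delta^{4/5},\label{p2}\\
\varphi=\int_0^{t_1}\tilde v\,dt+O(\delta^{1/5}),\qquad \p_y\varphi=O(\delta^{2/5}),\qquad |\varphi|/\kappa+|\p_y\varphi|\leq a^{3/4}.\label{p3}
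\end{gather}
\end{proposition}

\subsection{A new normal coordinate}
For unknowns $\bar u(t,z,\eta)$ and $q(t,z,\eta)$, write
\[
J=1+q,\qquad \Phi=\int_0^\eta q,\qquad \Psi=\int_0^\eta\bar uJ,
\]
and consider the system
\begin{equation}\label{eta}
\left\{
\begin{aligned}
&(\p_t-\p_\eta^2)\bar u=-\bar u\p_z\bar u+(J^{-2}-1)\p_\eta^2\bar u+f_g(t,\eta+\Phi),\\
&(\p_t-\p_\eta^2)q=-\p_z(\bar uJ)+\p_\eta\big((J^{-2}-1)\p_\eta q\big),\\
&\bar u|_{\eta=0}=\p_\eta q|_{\eta=0}=0,\qquad (\bar u,q)|_{t=0}=(u^0,0).
\end{aligned}
\right.
\end{equation}
Integrating the second equation in $\eta$ gives \eqref{Phi} below. Adding $J$ times the first equation to $\bar u$ times the second gives \eqref{mom}:
\begin{gather}
\p_t\Phi=-\p_z\Psi+J^{-2}\p_\eta q,\label{Phi}\\
\p_t(\bar uJ)+\p_z(\bar u^2J)=\p_\eta\big(J^{-1}\p_\eta\bar u+J^{-2}\bar u\,\p_\eta q\big)+Jf_g(t,\eta+\Phi).\label{mom}
\end{gather}

Suppose that $|q|\leq1/2$, and for real variables define $u$ by $u(t,z,\eta+\Phi)=\bar u(t,z,\eta)$. Then $\int_0^{\eta+\Phi}u\,dy=\Psi$. The normal velocity of $u$ is therefore
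\begin{equation}\label{vform}
v(t,z,\eta+\Phi)=-\p_z\Psi+\bar u\,\p_z\Phi.
\end{equation}
By the chain rule,
\[
\p_t\bar u+\bar u\p_z\bar u-J^{-2}\p_\eta^2\bar u
=\p_tu+u\p_zu-\p_y^2u+\big(\p_t\Phi+\bar u\p_z\Phi-J^{-2}\p_\eta q\big)\p_yu.
\]
The bracket equals $v$ by \eqref{Phi} and \eqref{vform}. Hence $u$ solves \eqref{prandtl} with force $f_g$.

\begin{lemma}\label{exist}
Under the hypotheses of Proposition \ref{pulse}, the system \eqref{eta} has a real solution on $[0,t_1]\times\Omega_{r-\iota/2}\times D_{h-\iota/2}$. With $U_*(t)=\heat{t}\big(u^0+g\int_0^{t/\tau}\zeta\big)$, it satisfies
\[
\cN_{t_1}(q)\lesssim\delta^{2/5},\qquad \cN_{t_1}(\bar u-U_*)\lesssim\delta^{4/5}\ell(z).
\]
\end{lemma}

\begin{proof}
We follow Nishida's iteration \cite{Ni}. All norms in $\eta$ are taken on $D_{h-\iota/2}$. We solve first on $[0,\tau]$ with $\mu=\delta^{-2}$, and then on $[\tau,t_1]$, where $f_g=0$, with $\mu=\delta^{1/5}$. In either case, measure time from the left endpoint, let $t_*$ be the length of the interval, and let $\Omega_{r_*}$ be the domain of the data. For $X=(\bar u,q)$ put
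\[
n(X;t,\varrho)=\sup_{z\in\Omega_\varrho}\big(\ell^{-1}\cN_t(\bar u)+\mu\,\cN_t(q)\big).
\]
Let $\mathcal TX$ solve the two heat equations in \eqref{eta} with right sides evaluated at $X$. Set $X_{-1}=0$ and $X_{k+1}=\mathcal TX_k$. Lemma \ref{heatlem} gives $n(X_0)\leq C_1E$. On the second interval this uses the bound obtained on the first.

We claim that, for any choice of $\varrho(s)>\varrho$,
\begin{equation}\label{lip}
n(\mathcal TX-\mathcal T\tilde X;t,\varrho)\leq\delta^{1/6}n(X-\tilde X;t,\varrho)
+C\mu\int_0^t\frac{n(X-\tilde X;s,\varrho(s))}{\varrho(s)-\varrho}\,ds,
\end{equation}
provided $n(X),n(\tilde X)\leq2C_1E$ at the points that occur. We apply Lemma \ref{heatlem} to three groups of terms.

The terms containing $\p_z$ are placed in $F_1$. By \eqref{cauchy}, Lemma \ref{basic}(i) and $E\leq\mu$, they give the integral in \eqref{lip}.

The terms $(J^{-2}-1)\p_\eta^2\bar u$, $(J^{-2}-1)\p_\eta^2q$ and $-2J^{-3}(\p_\eta q)^2$ are placed in $F_2$. We have
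\[
\langle q_1\p_\eta^2q_2\rangle_t+\langle\p_\eta q_1\,\p_\eta q_2\rangle_t\leq\Lambda^C\cN_t(q_1)\cN_t(q_2).
\]
For the second product, use $L^\infty_tL^2\times L^2_tL^\infty$ on unit intervals and sum against $w^2$. These terms thus have Lipschitz constant at most $\Lambda^CE/\mu\lesssim\delta^{1/5}$.

The force occurs only when $\mu=\delta^{-2}$, and is placed in $F_1$. In the notation of Lemma \ref{basic}(iii), $[\Phi]\leq C\delta^{-1}|q|_{h-\iota/2}\leq C\delta E$. That lemma gives the Lipschitz constant $\Lambda^C\delta E$. This proves \eqref{lip}.

Now put
\[
K=\frac{\iota}{16t_*},\qquad K_k=K\Big(2-\frac1{k+1}\Big),\qquad \Delta_k(t,\varrho)=r_*-\varrho-K_kt.
\]
In both cases $\mu/K\lesssim\delta^{1/5}$. We show by induction that
\begin{equation}\label{ind}
n(X_k-X_{k-1};t,\varrho)\leq C_1E\,\delta^{k/7}\big(1+Kt/\Delta_k\big)\qquad\text{where }\Delta_k>0.
\end{equation}
This holds for $k=0$. Assume it holds up to $k$. Where $\Delta_{k+1}>0$ we have $Kt/\Delta_i\leq(i+1)(i+2)$ for $i\leq k$. Summing over $i\geq1$ gives $n(X_{k-1}),n(X_k)\leq2C_1E$ there. Apply \eqref{lip} with $\varrho(s)=\varrho+\Delta_{k+1}(s,\varrho)/2$, and note that
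\[
\int_0^t\frac{2}{\Delta_{k+1}(s,\varrho)}\Big(1+\frac{2Ks}{\Delta_{k+1}(s,\varrho)}\Big)ds\leq\frac{6t}{\Delta_{k+1}(t,\varrho)}.
\]
Since $\delta^{1/6}+C\mu/K\leq\delta^{1/7}$, we obtain \eqref{ind} for $k+1$. Thus $X_k$ converges for $t\leq t_*$ and $\varrho=r_*-\iota/8$.

The two intervals together give a solution on $\Omega_{r-\iota/4}$ with $\cN_{t_1}(\bar u)\lesssim\delta^{2/5}\ell$ and $\cN_{t_1}(q)\lesssim\delta^{1/5}$. On $\Omega_{r-\iota/2}$ the second equation then yields
\[
\cN_{t_1}(q)\leq O(\delta^{2/5})+\Lambda^C\cN_{t_1}(q)^2,
\]
and the last term can be absorbed. Finally, $\bar u-U_*$ has zero data, and by the estimates above its sources are $O(\delta^{4/5}\ell)$ in the norms of Lemma \ref{heatlem}.
\end{proof}

\subsection{Proof of Proposition \ref{pulse}}
Integrate \eqref{mom} over $[0,t]\times[0,\eta]$.

By Lemma \ref{exist} and the Sobolev inequality on unit intervals, the time integrals of $|\p_\eta\bar u|/\ell$ and $|\p_\eta q|$ at any fixed point are $O(\delta^{2/5})$. So the viscous flux contributes $O(\delta^{2/5}\ell)$.

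The force contributes $\int_0^t\int_0^{\eta+\Phi}f_g$. Since $|\Phi|\leq\delta$ for $t\leq\tau$, this differs by $O(\delta)$ from a function independent of $z$.

By Lemmas \ref{exist} and \ref{basic}(i),
\[
|\bar u^2J-U_*^2|\lesssim\delta^{6/5}\ell^2e^{-2\delta\Re\eta},
\]
and the integral of this bound in $\eta$ is $O(\delta^{1/5}\ell^2)$. Replacing $U_*$ by $U$ costs less, because they agree for $t\geq\tau$.

Differentiating in $z$ and using \eqref{cauchy} and \eqref{Phi}, we find on $\Omega_{r-3\iota/4}\times D_{h-\iota/2}$ that
\begin{equation}\label{PsiPhi}
-\p_z\Psi=\tilde v+O(\delta^{1/5}),\qquad \Phi=\int_0^t\tilde v\,ds+O(\delta^{1/5}).
\end{equation}
In particular $|\Phi|\leq2\Lambda a^{4/5}$. For $\Re\eta\leq\delta^{-1/4}$ we also have $|\Phi|\lesssim\delta^{2/5}\Re\eta\lesssim\delta^{3/20}\kappa$. Hence $|\Phi|\leq C\Lambda a^{4/5}\kappa$ everywhere.

For $y\in D_{h-\iota}$, the equation $\varphi=\Phi(t,z,y-\varphi)$ is therefore solved by contraction in the disc $|\varphi|\leq\iota\kappa(y)/4$. The solution is holomorphic in $(z,y)$, and $\p_y\varphi=q/J=O(\delta^{2/5})$. Put $u(t,z,y)=\bar u(t,z,y-\varphi)$, which solves \eqref{prandtl} as shown above.

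Lemmas \ref{exist} and \ref{basic}(iii) give \eqref{p2} and the first bound in \eqref{p1}. On $\Omega_{r-\iota}$, \eqref{cauchy} gives $\bar u\p_z\Phi=O(\delta^{2/5})$ and $\p_y\tilde v=O(\delta^{2/5})$. The remaining assertions now follow from \eqref{vform} and \eqref{PsiPhi}, with $\varphi$ taken at time $t_1$. \qed

\section{Proof of Theorem \ref{step}: concentration of the profile}\label{sec4}

We have $H(z)=1-\frac32z^2+\cdots$ near $0$, and $|H|<1$ on $\mathbb R\setminus\{0\}$. Also $H\to0$ at infinity in $|\Im z|\leq\frac12|\Re z|$. So for small $r_0\leq1/10$,
\[
|H|\leq\tfrac32\ \text{ if }|\Im z|\leq r_0(1+|\Re z|),\qquad
|H|<1\ \text{ on }\Sigma=\{z\neq0:|\Im z|\leq2r_0|\Re z|\}.
\]

\begin{lemma}\label{profile}
If $r_0$ and then $\eps_0\leq1/10$ are fixed small enough, the following holds for every real $V$ satisfying (A4). There are $\bar x\in[-\frac12,\frac12]$ and $M\in[\sqrt{2N},2\sqrt N]$ such that $\frac12\leq V(\bar x)\leq2$ and
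\begin{equation}\label{conc}
-\frac{(V^N)''(\bar x+z/M)}{M^2V(\bar x)^N}=H(z)+o(1),
\end{equation}
uniformly for $|\Re z|\leq MP/2$ and $|\Im z|<\hat r(1+|\Re z|)$. For these $z$, the point $\bar x+z/M$ lies in $\Omega_{\hat r}$.
\end{lemma}

\begin{proof}
The last assertion follows from $|\bar x|+1/M\leq1$.

Put $b=r_0/4$. The disc $|z|<2b$ lies in $\Omega_r$, so $V-H$ is at most $C\eps_0$ in $C^3(|z|\leq3b/2)$. Hence $V$ has a real critical point $\bar x$ with
\[
|\bar x|+|V(\bar x)-1|\leq C\eps_0,\qquad c:=-V''(\bar x)/V(\bar x)\in[2,4].
\]
Set $M=\sqrt{cN}$ and $F(z)=\log\big(V(\bar x+z)/V(\bar x)\big)$. If $\eps_0$ is small in terms of $r_0$, then $F'''$ is bounded on $|z|\leq b$ by an absolute constant. So for small $r_0$ we have $|F(z)+cz^2/2|\leq c|z|^2/8$ there.

\underline{\it The case $|z|\leq Mb$.} The left side of \eqref{conc} equals $-\p_z^2e^{NF(z/M)}$. In our region $\Re z^2\geq\frac34|z|^2-1$, so $\Re NF(z/M)\leq\frac12-\frac14|z|^2$. The left side is thus bounded by $C(1+|z|^2)e^{-|z|^2/4}$. Since $NF(z/M)\to-z^2/2$ locally uniformly, \eqref{conc} follows.

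\underline{\it The case $|z|>Mb$.} For large $M$ we have $z/M\in\Sigma$. On $\Sigma\cap\{|z|\geq b\}$ we have $|H|\leq1-c_0$, with $c_0\in(0,\frac12)$ depending only on $r_0$. For small $\eps_0$, (A4) and periodicity give
\[
|V(\bar x+z/M)|\leq(1-c_0/2)V(\bar x).
\]
By \eqref{cauchy}, $|V'|+|V''|\leq\Lambda^C$ on $\Omega_{\hat r}$. So the left side of \eqref{conc} is at most $\Lambda^C(1-c_0/2)^{N-2}=o(1)$. Also $H(z)=o(1)$ in this region.
\end{proof}

\section{Completion of the proof of Theorem \ref{step}: a train of pulses}\label{sec5}

Let $u^0$ be admissible, and let $\bar x$ and $M$ be given by Lemma \ref{profile}. Note that $|V|\leq2$ on $\Omega_r$.

\subsection{Choice of the force}
Put $L=\Lambda^{-3}\delta^{-1}$ and $y_c=(Y+\Lambda^{-2})/\delta$, and define
\[
\chi(y)=A\big(e^{-(y-y_c)^2/L^2}-e^{-(y+y_c)^2/L^2}\big),\qquad m(y)=\int_0^y\chi^2,
\]
where $A>0$ is chosen so that $m(+\infty)=1$. On $D_1$ we have
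\begin{equation}\label{chi}
\begin{gathered}
|\chi^{(k)}|\lesssim\delta^{1/2+k}e^{-\delta\Re y}\quad(k\leq2),\qquad |m|\leq1+o(1),\\
|\chi|+|\chi'|\leq\delta^{10}e^{-\delta\Re y}\quad\text{unless }Y/\delta<\Re y<\hat Y/\delta.
\end{gathered}
\end{equation}
For a pair $b=(b_+,b_-)$ of functions of $z$, define the stripe
\[
W[b]=\chi(y)\big(b_+e^{iy}+b_-e^{-iy}\big).
\]
The function $e^{-t}W[b]$ vanishes at $y=0$ and solves the heat equation up to terms containing $\chi'$ or $\chi''$. Lemma \ref{heatlem} therefore gives
\begin{equation}\label{stripe}
\norm{\heat{t}W[b]-e^{-t}W[b]}_{r,1}\lesssim\delta^{3/2}\sup|b|,\qquad 0\leq t\leq\Lambda.
\end{equation}

Let $\eps=\delta^{1/10}$, and for $0\leq n\leq N$ set
\[
\alpha_{n,\pm}=\eps\,(\pm ia)^{-N}\binom Nn(-e)^{N-n},\qquad
\beta=-\frac{\hat a}{2\theta M^2V(\bar x)^N}.
\]
Then $|\alpha_n|\lesssim\eps$ and $|\beta|\leq C^Na$. Define the real functions
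\[
g_n=W[\alpha_n]\quad(n<N),\qquad
g_N=W\big[\alpha_N+(\beta/\eps,\beta/\eps)\big]-(\heat{N}u^0)(\bar x,\cdot).
\]
The force is
\[
f(t,y)=\sum_{n=0}^Nf_{g_n}(t-n,y).
\]
It does not depend on $z$. Since $|g_n(y)|\leq e^{-\delta y}$ for $y\geq0$, and each pulse is supported in $\tau/2<t-n<\tau$, the heat kernel bounds give \eqref{fbound}.

The expected stripe amplitudes are defined by $b_0=0$ and
\[
b_{n+1,\pm}=e^{-1\mp iaV}(b_{n,\pm}+\alpha_{n,\pm}).
\]
They satisfy $|b_n|\lesssim\eps$. By the binomial formula,
\begin{equation}\label{Q}
b_{N,\pm}+\alpha_{N,\pm}=\eps Q_\pm,\qquad
Q_\pm=\Big(\frac{1-e^{\mp iaV}}{\pm ia}\Big)^N,\qquad |Q_\pm-V^N|\leq C^Na.
\end{equation}

\subsection{The first $N$ pulses}

\begin{lemma}\label{train}
For $0\leq n\leq N$, the solution exists on $[0,n]$. On $\Omega_{r-n\iota}\times D_{1-n\iota}$ it satisfies
\[
u(n)=W[b_n]+\heat{n}u^0+R_n,\qquad \norm{R_n}\leq C_2^{\,n}a^{2/3}\delta^{7/10},\qquad v(n)=v^0+O(n\delta^{1/5}).
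\]
\end{lemma}

\begin{proof}
The case $n=0$ is clear. Assume the statement for some $n<N$. We apply Proposition \ref{pulse} to $u(n)$ and $g_n$, with $t_1=1$.

Here $\norm{U}\lesssim\delta^{3/5}$ uniformly in $n$, so $\int_0^yU^2=O(\delta^{1/5}\ell^2)$. Thus $\tilde v=v(n)+O(\delta^{1/5})$ and $|\tilde v|\leq4a$. The proposition applies, and \eqref{p1} gives the assertion on $v(n+1)$. By \eqref{p3} and (A3),
\[
\varphi=aV+O(\delta^{1/6})\qquad\text{for }\Re y\geq Y/\delta.
\]
By \eqref{stripe},
\[
U(1)=e^{-1}W[b_n+\alpha_n]+\heat{(n+1)}u^0+\heat{}R_n+O(\delta^{3/2})
\]
in norm. We substitute $y-\varphi$ for $y$, as required by \eqref{p2}.

By \eqref{chi} and \eqref{p3}, the function
\[
\chi(y-\varphi)e^{\pm i(y-\varphi)}-\chi(y)e^{\pm i(y-aV)}
\]
and its $y$-derivative are $O(\delta^{1/2+1/6}e^{-\delta\Re y})$. So the first term of $U(1)$ becomes $W[b_{n+1}]+O(\delta^{23/30})$ in norm. By Lemma \ref{basic}(iii), the substitution changes each remaining term by at most $\Lambda^Ca^{3/4}$ times its norm. Therefore
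\[
\norm{R_{n+1}}\leq C\norm{R_n}+\Lambda^Ca^{3/4}\delta^{7/10}+O(\delta^{23/30}).
\]
Since $23/30>7/10$, this closes the induction for a suitable $C_2$.
\end{proof}

\subsection{The last pulse}
We apply Proposition \ref{pulse} to $u(N)$ and $g_N$, with $t_1=\Lambda$. The bound by $E$ holds by \eqref{hier}. Put
\[
B_\pm=\eps Q_\pm+\beta/\eps,\qquad u^\flat=u^0-u^0(\bar x,\cdot).
\]
By Lemma \ref{train}, \eqref{stripe} and \eqref{Q},
\begin{equation}\label{Ulast}
U(t)=e^{-t}W[B]+\heat{(N+t)}u^\flat+\heat{t}R_N+O(\delta^{7/5})
\end{equation}
in norm. The first term is $O(\delta^{2/5})$ and the others are $O(\delta^{7/10})$.

In $\int_0^yU^2$, the products involving those other terms contribute $O(\delta^{2/5+7/10-1}\ell^2)$. The terms containing $\chi^2e^{\pm2iy}$ contribute $O(\delta^{4/5})$, after one integration by parts. Hence
\[
\int_0^yU^2=2e^{-2t}B_+B_-\,m(y)+O(\delta^{1/10}\ell^2).
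\]
Moreover,
\[
B_+B_-=\beta^2/\eps^2+\beta(Q_++Q_-)+O(\delta^{1/5}),
\]
and $\beta^2/\eps^2$ does not depend on $z$. So \eqref{vtilde} and \eqref{cauchy} give
\begin{equation}\label{vlast}
\tilde v=v^0+(1-e^{-2t})\,m(y)\,\beta\,\p_z^2(Q_++Q_-)+O(\delta^{1/10}).
\end{equation}
In particular $|\tilde v|\leq\Lambda^CC^Na\leq a^{4/5}$, and the proposition applies.

Since $(N+1)\iota\leq\Lambda^{-3/2}$, the solution now exists on $[0,T_1]\times\Omega_{\hat r}\times D_{1/2}$, and \eqref{ubound} follows from \eqref{p1}. At $t=\Lambda$ the stripe in \eqref{Ulast} has decayed by the factor $e^{-\Lambda}=\delta$. Using \eqref{p2} and Lemma \ref{basic}(iii) as before, we obtain
\begin{equation}\label{uend}
u(T_1)=\heat{T_1}u^\flat+R,\qquad \norm{R}_{\hat r,1/2}\leq a^{1/2}\delta^{7/10}.
\end{equation}

\subsection{Admissibility at the next scale}
Take $\theta^{1/4}\leq1/4$. By concavity of $\tanh$, we have $\theta\hat\kappa(\xi)\leq\theta^{1/4}\kappa(\theta\xi)$. Hence $\theta\hat D_1\subset D_{1/4}$. Together with Lemma \ref{profile}, this shows that $\hat u$ is defined on $\hat\Omega_{\hat r}\times\hat D_1$. Below we take $|\Re z|\leq MP/2$.

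\underline{\it Condition (A1).} By (A1) for $u^0$, and Cauchy's inequality when $z/M$ is small,
\[
|u^\flat(\bar x+z/M,\cdot)|_1\leq C\delta^{7/10}|z|/M.
\]
Since $Ma^{1/2}=o(1)$, \eqref{uend} and Lemma \ref{heatlem} give
\[
M\,|u(T_1,\bar x+z/M,\cdot)|_{1/2}\leq C\delta^{7/10}\hat\ell(z).
\]
As $\theta\hat\Lambda\leq\Lambda$, the new weight centered at $\xi_0$ is bounded at $\xi$ by the old weight centered at $\theta\xi_0$, evaluated at $\theta\xi$. By Lemma \ref{basic}(ii), applied to $g$ and $g'$, the new norm $|g(\theta\,\cdot)|_1$ is then at most $C\theta^{-1/2}$ times the old norm $|g|_{1/2}$. Thus $\hat u$ has norm at most $C\theta^{3/2}\delta^{7/10}$, with $C$ independent of $\theta$. This is at most $\hat\delta^{7/10}$ if $\theta$ is small.

\underline{\it Conditions (A2) and (A4).} We have $\hat v(z,y)=\theta v(T_1,\bar x+z/M,\theta y)$. By \eqref{Q} and \eqref{cauchy},
\[
\big|\beta\p_z^2(Q_++Q_-)-2\beta(V^N)''\big|\leq\Lambda^CC^Na^2=o(a).
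\]
So \eqref{vlast}, \eqref{p1}, Lemma \ref{profile} and the choice of $\beta$ yield
\[
\big|\hat a^{-1}\hat v(z,y)-m(\theta y)H(z)\big|\leq3\theta+o(1).
\]
By \eqref{chi}, $m(Y/\delta)=o(1)$ and $m(\hat Y/\delta)=1+o(1)$. For $\theta\leq\eps_0/4$, we obtain (A2), (A4) and $|\hat v(0,Y/\hat\delta)|\leq\hat a/4$.

\underline{\it Condition (A3).} For $\Re y\geq\hat Y/\delta$, \eqref{Ulast} and \eqref{chi} give $U=O(\delta^{7/10}\ell e^{-\delta\Re y})$. Hence $\int_{\hat Y/\delta}^yU^2=O(\delta^{2/5}\ell^2)$. By \eqref{vtilde}, \eqref{p1}, Lemma \ref{train} and (A3) for $u^0$,
\[
|v(T_1,\cdot,y)-v(T_1,\cdot,\hat Y/\delta)|\leq2\delta^{1/6}+O(\delta^{1/5})\leq3\delta^{1/6}.
\]
This gives (A3) for $\hat u$ once $3\theta\leq\theta^{1/6}$.

We fix $\theta$ to satisfy these four smallness conditions. Theorem \ref{step} is proved. \qed

\section{Proof of the main result Theorem \ref{main}}\label{sec6}

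{\it Step (i). The initial datum.} Fix a small $\delta_1$ and put $\delta_j=\theta^{j-1}\delta_1$, with corresponding $\Lambda_j$, $N_j$ and $a_j$. Let $r_1=r_0$, $Y_1=1$, and
\[
r_{j+1}=r_j-\Lambda_j^{-3/2},\qquad Y_{j+1}=Y_j+2\Lambda_j^{-2}.
\]
Since $\Lambda_j=\Lambda_1+(j-1)\log(1/\theta)$, we have $r_j\geq r_0/2$ and $Y_j\leq2$ for all $j$ if $\delta_1$ is small.

Let $\rho_1$ be small and $P=2\pi/\rho_1$. Define
\[
G(z)=\sum_{k\in\mathbb Z}(z-kP)e^{-(z-kP)^2/2},\qquad \psi(s)=1-e^{-\Lambda_1s^2},\qquad
u_1^0=-a_1\delta_1G(z)\psi'(\delta_1y).
\]
This entire function has norm $O(\delta_1)$, and its normal velocity is $a_1G'(z)\psi(\delta_1y)$. For large $P$, we have $|G'-H|\leq\eps_0/2$ on $\Omega_{r_0}\cap\{|\Re z|\leq P/2\}$. On $D_1$ we have $|\psi(\delta_1y)|\leq1+o(1)$, and $|\psi(\delta_1y)-1|\leq2\delta_1$ when $\Re y\geq1/\delta_1$. So $u_1^0$ is $(\delta_1,r_1,Y_1)$-admissible.

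{\it Step (ii). Iteration.} Repeated use of Theorem \ref{step} gives solutions $u_j$, forces $f_j$ and numbers $\bar x_j$, $M_j$. Starting from $t_1=x_1=0$, put
\[
t_{j+1}=t_j+\delta_j^2(N_j+\Lambda_j),\qquad x_{j+1}=x_j+\rho_j\bar x_j,\qquad \rho_{j+1}=\rho_j/M_j.
\]
Then $(t_j,x_j,Y_j)$ converges to a point $(T,x_*,y_*)$ with $1\leq y_*\leq2$. On $[t_j,t_{j+1}]$ define
\[
u=\frac{\rho_j}{\delta_j^2}\,u_j\Big(\frac{t-t_j}{\delta_j^2},\frac{x-x_j}{\rho_j},\frac y{\delta_j}\Big),\qquad
f=\frac{\rho_j}{\delta_j^4}\,f_j\Big(\frac{t-t_j}{\delta_j^2},\frac y{\delta_j}\Big).
\]
By \eqref{scaling} and the definition of $\hat u$, the pieces match and solve \eqref{prandtl} on $[0,T)$. Property (i) follows from \eqref{ubound} and Lemma \ref{basic}(i).

Since $M_j\to\infty$, we have $\rho_j\leq C_n\rho_1\delta_j^n$ for every $n$, with $C_n$ independent of $\rho_1$. By \eqref{fbound}, each function $e^y\p_t^k\p_y^mf$ tends to zero uniformly as $t\to T$. Extended by zero, $f$ therefore satisfies \eqref{force}. Each of its seminorms is at most a constant times $\rho_1$, which gives the last assertion of the theorem.

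On compact subintervals of $[0,T)$, Cauchy's inequality bounds all $x$-derivatives of $u$ in the same weighted $H^1_y$ norm as $u$. The usual bootstrap for the one-dimensional heat equation then shows that $\p_yu$ is bounded on these subintervals and that $u$ is smooth for $t>0$.

{\it Step (iii). Upper bounds.} For $t\in[t_j,t_{j+1}]$ we have $T-t=\delta_j^{2+o(1)}$. By \eqref{ubound} and \eqref{cauchy},
\[
\norm{\p_xu(t)}_{L^\infty}\lesssim\delta_j^{-8/5}=(T-t)^{-4/5+o(1)},\qquad
\int_0^T\norm{v}_{L^\infty}^2dt\leq\sum_j2\Lambda_ja_j^{3/2}<\infty.
\]
The maximum principle bounds $u$. It also bounds $\omega=\p_yu$, which solves
\[
(\p_t+u\p_x+v\p_y-\p_y^2)\omega=\p_yf,\qquad \p_y\omega|_{y=0}=-f|_{y=0}=0.
\]
It follows that $(\p_t-\p_y^2)u\in L^1(0,T;L^\infty)$, so $u$ is continuous up to $T$. This proves (ii).

{\it Step (iv). Blow-up.} For $j\geq2$, condition (A4) and the last assertion of Theorem \ref{step} give
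\[
v(t_j,x_j,Y_j)\geq\frac{3a_j}{4\delta_j},\qquad |v(t_j,x_j,Y_{j-1})|\leq\frac{a_j}{4\delta_j}.
\]
Since $\p_yv=-\p_xu$ and $Y_j-Y_{j-1}\leq1$, there is $y_j\in[Y_{j-1},Y_j]$ with
\[
-\p_xu(t_j,x_j,y_j)\geq\frac{a_j}{2\delta_j}.
\]
Finally $a_j/\delta_j=(T-t_j)^{-1/2+o(1)}$, and both $(x_j,Y_j)$ and $(x_j,y_j)$ converge to $(x_*,y_*)$. This proves (iii), and with it Theorem \ref{main}. \qed

\appendix
\section{Linear estimates on the domains $D_h$}

\begin{lemma}\label{basic}
Let $1/4\leq h\leq1$. In (ii) and (iii), let $s>0$ and $h+s\leq1$.
\begin{enumerate}[(i)]
\item On $D_h$ we have $|g(y)|\leq Ce^{-\delta\Re y}|g|_h$, and hence $|g_1g_2|_h\leq C|g_1|_h|g_2|_h$. Conversely, $|g|+|g'|\leq e^{-\delta\Re y}$ implies $|g|_h\leq C\Lambda^{1/2}$.
\item Put $g^\sharp(\xi)=\sup\{|g(y)|:\ |y-\gamma_\varsigma(\xi)|\leq s\kappa(\xi)/4,\ |\varsigma|\leq h\}$. Then
\[
\norm{wg^\sharp}_{L^2(\mathbb R_+)}\leq Cs^{-1}\sup_{|\varsigma|<h+s}\norm{g}_w.
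\]
\item Put $[\varphi]=\sup_{D_h}(|\varphi|/\kappa+|\varphi'|)$. If $[\varphi_1],[\varphi_2]\leq s/8$, then
\[
|g(\cdot+\varphi_1)-g(\cdot+\varphi_2)|_h\leq Cs^{-2}[\varphi_1-\varphi_2]\,|g|_{h+s}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the Sobolev inequality on $[\xi_0,\xi_0+1]$ and the definition of $w$.

Since $|\kappa'|\leq\delta^{1/4}$, the disc of radius $s\kappa(\xi)/2$ about $\gamma_\varsigma(\xi)$ lies in $D_{h+s}$ for $|\varsigma|\leq h$. Both $\kappa$ and $w$ vary by a bounded factor on $|\xi'-\xi|\leq\kappa(\xi)$. The mean value inequality gives
\[
g^\sharp(\xi)^2\leq\frac{C}{s^2\kappa(\xi)}\int_{|\xi'-\xi|\leq\kappa(\xi)}\int_{|\varsigma|<h+s}|g(\gamma_\varsigma(\xi'))|^2\,d\varsigma\,d\xi'.
\]
Multiplying by $w^2$ and integrating in $\xi$ proves (ii).

By Cauchy's inequality,
\[
|g(y+\varphi_1)-g(y+\varphi_2)|\leq8s^{-1}[\varphi_1-\varphi_2]\,g^\sharp(\Re y).
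\]
The same holds for $g'$. The chain rule and (ii) give (iii).
\end{proof}

\begin{lemma}\label{heatlem}
Let $g$ solve $(\p_t-\p_y^2)g=F_1+F_2$ on the half-line, with $g(0)=g_0$ and the homogeneous Dirichlet or Neumann condition. Suppose that $g_0$, $F_1$ and $F_2$ are holomorphic on $D_h$. In the Dirichlet case, suppose also that $g_0$ and $F_1$ vanish at $y=0$. If the right side below is finite, then $g$ is holomorphic on $D_h$ and
\[
\cN_t(g)\leq C\Big(|g_0|_h+\int_0^t|F_1(s)|_h\,ds+\Lambda^{1/2}\langle F_2\rangle_t\Big),\qquad 0\leq t\leq2\Lambda.
\]
\end{lemma}

\begin{proof}
The two semigroups have the entire kernels
\[
(4\pi t)^{-1/2}\big(e^{-(y-y')^2/4t}\mp e^{-(y+y')^2/4t}\big).
\]
For $y=\gamma_\varsigma(\xi)$, move the path of integration to $y'=\gamma_\varsigma(\xi')$. Its slope is at most $\delta^{1/4}$, so the kernels are bounded there by $Ct^{-1/2}e^{-|\xi-\xi'|^2/8t}$. Duhamel's formula thus defines a holomorphic function that solves the equation along each contour. By applying the semigroup for a short time to the data and the sources, and then passing to the limit, we may assume that $g$ is smooth in $y$.

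Along $\gamma_\varsigma$ we have $\p_y=c(\xi)\p_\xi$, with $|c-1|+|c'|\leq C\delta^{1/4}$. Also $|w'|\leq2w/\Lambda$. For $G=g$ and $G=\p_yg$, integration by parts gives, up to a boundary term,
\[
\Re\int w^2\,\overline G\,\p_y^2G\,d\xi\leq-\tfrac34\norm{\p_yG}_w^2+C\Lambda^{-2}\norm{G}_w^2.
\]
For $G=g$, the boundary term vanishes by the boundary condition. For $G=\p_yg$, we integrate $\p_yF_2$ by parts as well. The boundary term is then a multiple of $(\p_y^2g+F_2)\overline{\p_yg}=(\p_tg-F_1)\overline{\p_yg}$ at $y=0$, which also vanishes.

Hence $Z=\norm{g}_w^2+\norm{\p_yg}_w^2$ satisfies
\[
Z'+\norm{\p_y^2g}_w^2\leq C\Lambda^{-2}Z+C\big(|F_1|_h+\norm{F_2}_w\big)Z^{1/2}+C\norm{F_2}_w^2.
\]
We apply Gronwall's inequality on $[0,t]$ and take the supremum over $\varsigma$ and $\xi_0$.
\end{proof}

\end{document}
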